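\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\val}{\mathsf{v}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{maintheo}{Theorem}
\renewcommand{\themaintheo}{\Alph{maintheo}}
\theoremstyle{definition}
\newtheorem{exam}[theo]{Example}
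\newtheorem{rema}[theo]{Remark}
\newtheorem{defi}[theo]{Definition}
\setlist[enumerate,1]{label=\textup{(\arabic*)},leftmargin=0.75cm}
\setlist[itemize,1]{leftmargin=0.75cm}

\begin{document}

\title[Differential operators on rings of invariants]{Krull domains of symbols and differential operators on rings of invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be the ring of invariants of a complex reductive group acting on a smooth affine variety.
Schwarz conjectured that the ring of differential operators of $R$ has a finitely generated associated graded algebra.
We prove this conjecture, and we identify the graded algebra with the Krull domain of functions on the cotangent bundle of the smooth locus of $\Spec R$.
This domain has symplectic singularities and the same class group as $R$.
In particular, the ring of differential operators is finitely generated and noetherian.
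The results also hold for operators on divisorial ideals, and for invariants of maximal unipotent subgroups.
\end{abstract}

\maketitle

\section*{Introduction and summary of results}

The ring $D(R)$ of differential operators of a finitely generated complex algebra $R$ is filtered by order, and $\gr D(R)$ is commutative.
If $R$ is regular, then $\gr D(R)$ is the coordinate ring of the cotangent bundle, and it follows that $D(R)$ is finitely generated and noetherian.
Both properties can fail for normal domains, as Bernstein--Gelfand--Gelfand showed for the cone over a plane cubic \cite{BGG}.

Rings of invariants have long been expected to behave like regular rings in this respect.
Let a reductive group $G$ act on a smooth affine variety $Z$, and put $R=\cO(Z)^G$.
In \cite{Sch}, Schwarz conjectured that \emph{$\gr D(R)$ is always finitely generated}.
This is known for finite groups by Kantor \cite{Kan}, for tori by Musson \cite{Mus}, and for the classical rings of invariants by Levasseur--Stafford \cite{LS1}.
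Schwarz proved it whenever every operator on $R$ is induced by an invariant operator on $Z$ of the same order, and he verified this lifting property for wide classes of sufficiently large representations.
The lifting property is false in general, already for a reflection of the line.
Further results are due to Van den Bergh \cite{VdB} for $\mathrm{SL}_2$ and to Traves \cite{Tra} for Grassmannians.
To our knowledge the general case has remained open, as has the weaker statement that $D(R)$ is noetherian.

Among invariants of a maximal unipotent subgroup $N\subseteq G$, the best understood case is the basic affine space $G/N$.
Its differential operators were studied in \cite{BBP,LS2,GR}.
Gannon \cite{Gan} proved that the affine closure of $T^*(G/N)$ has symplectic singularities, and Fu--Liu \cite{FL} study the same question for horospherical spaces.

Our first main result settles Schwarz's conjecture, with no hypothesis on the action.
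For a normal affine domain $R$, let $U$ be the smooth locus of $\Spec R$, and call $S(R)=\cO(T^*U)$ the \emph{algebra of symbols}.
For each nonzero divisorial ideal $I$ of $R$, principal symbols embed $\gr D(I)$ in $S(R)$.
Here $D(I)$ is the ring of differential operators from $I$ to itself.

\begin{maintheo}\label{Thm:A}
Let a complex reductive group $G$ act on a smooth affine variety $Z$.
Let $H$ be either $G$ or a maximal unipotent subgroup of $G$, and put $R=\cO(Z)^H$.
Then $\gr D(R)=S(R)$, and this algebra is finitely generated.
More generally, $\gr D(I)=S(R)$ for every nonzero divisorial ideal $I$ of $R$.

In particular, $D(R)$ and all the rings $D(I)$ are finitely generated noetherian domains.
\end{maintheo}

The commutative half of this statement is part of our second main result.

\begin{maintheo}\label{Thm:B}
For $R$ as in Theorem~\ref{Thm:A}, the algebra $S(R)$ is a finitely generated Gorenstein Krull domain.
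Its spectrum has symplectic singularities, and $\Cl(S(R))\cong\Cl(R)$.
\end{maintheo}

For large representations, the symplectic property is closely related to the theorem of Herbig--Schwarz--Seaton on symplectic quotients \cite{HSS}.
In general $\Spec S(R)$ differs from the symplectic quotient, and it need not be finite over it; see Example~\ref{Ex:line}.

A similar setting appears in the work of Garcia Elsener--Lampe--Smertnig on cluster algebras \cite{GELS}.
They invert a cluster in a Krull domain and obtain a Laurent polynomial ring.
What remains to be understood is the finite set of height-$1$ primes lost in this localization.
They examine these primes in other charts, and Nagata's Theorem converts the outcome into information on the class group.
The algebra $S(R)$ has a similar description.
Inverting one element $f$ turns it into the coordinate ring of a smooth affine variety, and $S(R)$ is cut out of this ring by the height-$1$ primes over $f$.
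We realize these primes on an auxiliary smooth model, on which the symplectic volume form turns out to have no poles.
This allows us to apply the finite generation theorem of Birkar--Cascini--Hacon--McKernan \cite{BCHM}.

It then has to be shown that each symbol comes from an operator.
For this we quantize the smooth locus of a terminal model, using the work of Bezrukavnikov--Kaledin \cite{BK} and Losev \cite{Los1}.
The idea of quantizing this locus is Losev's \cite{Los2}.
The result is a statement about operators on half-densities.
Nagata's Theorem lets us translate it by any element of $\Cl(R)$, and an interpolation in the twisting parameter removes the half-densities.

Section~\ref{sec:prelim} fixes notation and states the results that we quote.
Section~\ref{sec:krull} gives a finite generation criterion for Krull domains with a volume form, which we use in Section~\ref{sec:symbols} to prove Theorem~\ref{Thm:B}.
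Theorem~\ref{Thm:A} is proved in Section~\ref{sec:lifting}.
Examples follow in Section~\ref{sec:examples}, and open questions in Section~\ref{sec:further}.

\section{Preliminaries}\label{sec:prelim}

We work over $\C$.
Varieties are irreducible, and reductive groups need not be connected.
(An action on a disconnected smooth affine scheme reduces to the actions of the stabilizers on its components.)
For a function $f$ on a variety $T$, we write $T_f$ for the open set where $f\neq0$.

\subsection{Krull domains}

Our reference is \cite{Fos}.
If $T$ is a normal variety, then $\cO(T)$ is a Krull domain, but it need not be finitely generated, even when $T$ is smooth and quasi-affine.
This is the source of the counterexamples to Hilbert's fourteenth problem; see for instance \cite{Tot}.
For $0\ne f\in\cO(T)$ we have $\cO(T)_f=\cO(T_f)$.
If $\val_1,\dots,\val_t$ are the valuations of the components of $\{f=0\}$, then
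\begin{equation}\label{eq:krull}
\cO(T)=\{\,b\in\cO(T_f)\mid \val_i(b)\ge0\text{ for }i=1,\dots,t\,\}.
\end{equation}
When $T$ is quasi-affine, the $\val_i$ are the valuations of the height-$1$ primes of $\cO(T)$ containing $f$.

We use Nagata's Theorem in its geometric form.
If $T$ is a nonempty open subset of a normal variety $M$, then $\Cl(M)\to\Cl(T)$ is surjective, and its kernel is generated by the prime divisors contained in $M\setminus T$.
A divisor on $T$ is lifted by taking closures.

\begin{lemm}\label{Lem:big}
Let $T$ be a normal quasi-affine variety such that $B=\cO(T)$ is finitely generated.
Then $T$ is an open subset of $\Spec B$ whose complement has codimension at least $2$.
\end{lemm}

\begin{proof}
The map $T\to\Spec B$ is an open immersion because $T$ is quasi-affine.
Suppose that a height-$1$ prime of $B$ lies outside $T$.
By the approximation property of Krull domains, some rational function has a pole at this prime and at no other.
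This function is regular on $T$ but is not in $B$, a contradiction.
\end{proof}

\subsection{Differential forms and birational models}

A \emph{divisorial valuation} of a function field is the order of vanishing along a prime divisor $E$ of a smooth model.
Whether a rational differential form is regular at the generic point of $E$ depends only on the valuation.
So does the order of a form of top degree along $E$.

\begin{defi}[Regularity over a subalgebra]
Let $A$ be a finitely generated domain.
A rational differential form on $\Spec A$ is \emph{$A$-regular} if it is regular at every divisorial valuation that is nonnegative on $A$.
\end{defi}

It is equivalent to ask that the form be regular on one, and then on every, resolution of $\Spec A$.
If $A\subseteq A'$ have the same quotient field, then an $A$-regular form is $A'$-regular.

For a smooth variety $U$, let $\omega_U$ be the canonical symplectic form on $T^*U$.
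We grade $\cO(T^*U)=\bigoplus_k H^0(U,S^kT_U)$ by $k$.
The sign of the Poisson bracket is fixed by $\{\xi,f\}=\xi(f)$, for vector fields $\xi$ and functions $f$ on $U$.

\begin{defi}[Symplectic closure]
A smooth quasi-affine variety $U$ \emph{has a symplectic closure} if $B=\cO(T^*U)$ is finitely generated and $\omega_U$ is $B$-regular.
\end{defi}

In this case, by Lemma~\ref{Lem:big}, the variety $\Spec B$ has symplectic singularities in the sense of Beauville \cite{Bea}.
Its canonical divisor is trivial and its discrepancies are nonnegative.
Hence it has rational Gorenstein singularities \cite[Theorem 5.22]{KM}.

Every smooth affine variety has a symplectic closure.
The property passes to products, as one sees by taking products of resolutions.

\begin{theo}[{\cite[Theorem 1.2 and Corollary 1.4.2]{BCHM}}]\label{Thm:BCHM}
Let $Y_1\to Y$ be a projective birational morphism, with $Y_1$ smooth and $Y$ normal and affine.
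\begin{enumerate}
\item If $\Delta$ is a $\Q$-divisor on $Y_1$ with simple normal crossing support and coefficients in $[0,1)$, then $\bigoplus_{m\ge0}H^0(Y_1,\lfloor m(K_{Y_1}+\Delta)\rfloor)$ is a finitely generated algebra.
\item The $K_{Y_1}$-minimal model program over $Y$, with scaling of an ample divisor, ends with a terminal variety whose canonical divisor is nef over $Y$.
\end{enumerate}
\end{theo}

The bigness hypotheses of \cite{BCHM} are automatic here, since $Y_1\to Y$ is birational.

\subsection{Differential operators}\label{ssec:diff}

Let $U$ be a smooth variety, and let $L$ be a line bundle on $U$.
Choose a finite affine cover $(V_a)$ with generators $e_a$ of $L$ and $\nu_a$ of the canonical bundle $K_U$.
Write $e_b=g_{ab}e_a$ and $\nu_b=\kappa_{ab}\nu_a$ on overlaps.

\begin{defi}[Twisted operators]
Let $s$ be an indeterminate.
The sheaf $\cD(L,s)$ is obtained by gluing the sheaves $\cD_{V_a}[s]$ of differential operators according to the rule
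\[
P_a=g_{ab}\,\kappa_{ab}^{s}\,P_b\,\kappa_{ab}^{-s}\,g_{ab}^{-1}.
\]
Here conjugation by $\kappa^s$ fixes functions and sends a vector field $\xi$ to $\xi-s\,\xi(\kappa)/\kappa$.
For $c\in\C$ we put $\cD(L,c)=\cD(L,s)/(s-c)$.
\end{defi}

These sheaves are filtered by order, with $\gr\cD(L,c)=\bigoplus_k S^kT_U$.
The sheaf $\cD(L,0)$ consists of the differential operators on $L$, and
\begin{equation}\label{eq:shift}
\cD(L,c+n)\cong\cD(L\otimes K_U^{n},c)\qquad(n\in\Z).
\end{equation}
We say that \emph{symbols lift} for such a filtered sheaf if, for every $k$, each element of $H^0(U,S^kT_U)$ is the symbol of a global section of order at most $k$.

Now let $U$ be the smooth locus of $\Spec R$, for a normal affine domain $R$.
A nonzero divisorial ideal $I$ restricts to a line bundle $L$ on $U$.
The operators of order at most $k$ on $I$ form the module $\Hom_R(P^k(I),I)$, where $P^k(I)$ is the module of principal parts.
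This module is reflexive because $I$ is, so it equals its module of sections over $U$.
Therefore
\begin{equation}\label{eq:global}
D(I)=H^0(U,\cD(L,0))\quad\text{as filtered algebras.}
\end{equation}

\subsection{Quantizations}

Let $M$ be a smooth symplectic variety with an action of $\Gm$ for which the Poisson bracket has weight $-1$.
The basic example is $T^*U$, with the action given by the grading.

\begin{defi}[Graded quantizations]
A \emph{graded quantization} of $M$ is a sheaf $\cA$ of flat, $\hbar$-adically complete $\C[[\hbar]]$-algebras, together with the following data.
\begin{enumerate}
\item An isomorphism $\cA/\hbar\cA\cong\cO_M$ under which $\hbar^{-1}[\ ,\ ]$ induces the Poisson bracket.
\item A lift of the action of $\Gm$ to algebra automorphisms of $\cA$, such that $\hbar$ has weight $1$ and the action on sections of $\cA/\hbar^n\cA$ over stable open sets is rational.
\end{enumerate}
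It is \emph{even} if it has a $\C$-linear equivariant anti-automorphism $\sigma$ that induces the identity on $\cO_M$ and satisfies $\sigma(\hbar)=-\hbar$.
\end{defi}

\begin{theo}[Bezrukavnikov--Kaledin \cite{BK}, Losev {\cite[\S2.3]{Los1}}]\label{Thm:BKL}
If $H^1(M,\cO_M)=H^2(M,\cO_M)=0$, then $M$ has an even graded quantization, namely the one with period zero.
\end{theo}

In \cite{Los1} the weight of $\hbar$ is $2$, so the result is applied to the square of our action.
The element $-1$ then acts trivially on $\hbar$ and modulo $\hbar$.
Having finite order, it acts trivially on $\cA$, and we obtain the statement above.

\section{Krull domains with a volume form}\label{sec:krull}

The following criterion has the same setting as \cite[Theorem 3.1]{GELS}: a Krull domain with a known localization.
Here the height-$1$ primes over the inverted element are used to prove finite generation.

\begin{theo}\label{Thm:Criterion}
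Let $T$ be a smooth variety with a nowhere vanishing form $\Omega$ of top degree, and put $B=\cO(T)$.
Suppose that there are a finitely generated subalgebra $A\subseteq B$ and an element $0\ne f\in A$ such that
\begin{enumerate}
\item $T_f$ is affine and $A_f=B_f$;
\item $\Omega$ is $A$-regular.
\end{enumerate}
Then $B$ is finitely generated.
\end{theo}

\begin{proof}
Since $B$ is normal, we may replace $A$ by its normalization.
Put $Y=\Spec A$, so that $Y_f=T_f$.
Let $\val_1,\dots,\val_t$ be the valuations in \eqref{eq:krull}.
They are divisorial and nonnegative on $A$, and their centers on $Y$ lie in $\{f=0\}$.

By repeatedly blowing up these centers \cite[Lemma 2.45]{KM} and then resolving, we obtain a projective birational morphism $Y_1\to Y$ with the following properties.
It is an isomorphism over $Y_f$, the variety $Y_1$ is smooth, the locus $\{f=0\}$ in $Y_1$ has simple normal crossings, and each $\val_i$ is the valuation of a component $E_i$ of this locus.
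Let $D_1,\dots,D_r$ be the other components.
By \eqref{eq:krull},
\begin{equation}\label{eq:complement}
B=\cO\big(Y_1\setminus(D_1\cup\dots\cup D_r)\big).
\end{equation}

The form $\Omega$ has neither zeros nor poles on $Y_f$.
It has order zero along each $E_i$, because $\val_i$ comes from a divisor of $T$.
By (2) it has no poles on $Y_1$.
Thus we may take
\[
K_{Y_1}=\dv(\Omega)=\sum_{j=1}^r a_jD_j\quad\text{with }a_j\ge0.
\]
Put $\Delta=\frac12\sum_jD_j$ and $D=K_{Y_1}+\Delta$.
Then $D$ is effective, and its support is exactly $D_1\cup\dots\cup D_r$.
By \eqref{eq:complement}, the ring $B$ is the union of the spaces $H^0(Y_1,\lfloor mD\rfloor)$ inside the function field.
It is therefore a homomorphic image of $\bigoplus_mH^0(Y_1,\lfloor mD\rfloor)$, which is finitely generated by Theorem~\ref{Thm:BCHM}(1).
\end{proof}

\begin{rema}
In (2) one cannot allow simple poles.
An upper cluster algebra with principal coefficients is the ring of functions on a finite union of tori, and it satisfies (1).
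Its volume form $\bigwedge_i dx_i/x_i$ has at most a simple pole at each divisorial valuation.
Nevertheless such an algebra can fail to be noetherian \cite{GHK}; the first example of an infinitely generated upper cluster algebra is due to Speyer \cite{Spe}.
\end{rema}

\section{Symbols on quotients}\label{sec:symbols}

In this section we verify the hypotheses of Theorem~\ref{Thm:Criterion} for cotangent bundles of quotients.
The subalgebra $A$ will consist of the symbols that come from invariant symbols upstairs.

\subsection{Descent of the symplectic form}

We need the following standard fact.
For related results on forms on reductive quotients, see \cite{Bri}.

\begin{lemm}\label{Lem:descent}
Let $g\colon Y'\to Y$ be a surjective morphism of smooth varieties, and let $\eta$ be a rational differential form on $Y$.
If $g^*\eta$ is regular, then so is $\eta$.
\end{lemm}

\begin{proof}
Let $E\subseteq Y$ be a prime divisor.
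Its preimage has pure codimension $1$ and maps onto $E$, so some prime divisor $F\subseteq Y'$ dominates $E$.
Choose a general point of $F$, and local coordinates $y_1,\dots,y_n$ at its image with $E=\{y_1=0\}$.
Then $g^*y_1=z^e$ for an analytic local equation $z$ of $F$ and some $e\ge1$.
By generic smoothness of $F\to E$, the functions $z,g^*y_2,\dots,g^*y_n$ are part of a coordinate system.

Write $\eta=\sum_J\eta_J\,dy_J$.
In these coordinates, the coefficient of $g^*\eta$ that corresponds to $J$ has order $e\ord_E(\eta_J)$ along $F$ if $1\notin J$, and order $e\ord_E(\eta_J)+e-1$ if $1\in J$.
Either number is negative when $\ord_E(\eta_J)\le-1$.
Hence $\eta$ has no pole along $E$.
\end{proof}

\begin{theo}\label{Thm:Quotient}
Let a reductive group $G$ act on a smooth quasi-affine variety $Z$ that has a symplectic closure.
Put $R=\cO(Z)^G$.
Suppose that the restriction map
\begin{equation}\label{eq:der}
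\Der(\cO(Z))^G\longrightarrow\Der(R)
\end{equation}
has torsion cokernel.
Then the smooth locus $U$ of $\Spec R$ has a symplectic closure.
\end{theo}

\begin{proof}
Put $C=\cO(T^*Z)$ and $B=\cO(T^*U)$.
The algebra $\cO(Z)$ is the part of degree $0$ of $C$, so it is finitely generated.
Hence $R$ is a normal affine domain.
Let $\pi\colon Z\to X=\Spec R$ be the natural map, and consider the vector bundle $P=\pi^{-1}(U)\times_UT^*U$ over $\pi^{-1}(U)$.
It carries two maps,
\[
q\colon P\to T^*U,\ (z,\xi)\mapsto\xi,\qquad j\colon P\to T^*Z,\ (z,\xi)\mapsto(d\pi_z)^*\xi .
\]
The map $q$ is dominant and $G$-invariant, and $j$ is equivariant.
The tautological $1$-forms of $T^*U$ and $T^*Z$ have the same pullback to $P$, since both take the value $\langle\xi,d\pi(\dot z)\rangle$ on a tangent vector with component $\dot z$ along $Z$.
Consequently
\begin{equation}\label{eq:forms}
j^*\omega_Z=q^*\omega_U.
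\end{equation}

\emph{Step 1: the subalgebra $A$.}
An element $a\in C^G$ of degree $k$ is an invariant symmetric $k$-derivation of $\cO(Z)$.
It restricts to a symmetric $k$-derivation of $R$, and so defines $\bar a\in B$.
By construction $j^*a=q^*\bar a$.
As $q^*$ is injective, $a\mapsto\bar a$ is an algebra homomorphism $C^G\to B$.
Its image $A$ is finitely generated and contains $R$.

Choose $0\ne f\in R$ such that $X_f$ is smooth and \eqref{eq:der} becomes surjective after inverting $f$.
Then $(T^*U)_f=T^*X_f$ is affine, and its coordinate ring $B_f$ is generated by $R_f$ and $\Der(R_f)$.
Hence $A_f=B_f$.

Let $\Gamma$ be the closure of $j(P)$ in $\Spec C$.
It is an irreducible affine $G$-variety that meets the smooth open subset $T^*Z$.
Since $G$ is reductive, $\cO(\Gamma)^G$ is the image of $C^G$ under $j^*$, which is $A$.
Thus $\Gamma\to Y=\Spec A$ is the quotient by $G$.

\emph{Step 2: the form $\omega_U$ is $A$-regular.}
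Let $Y_1\to Y$ be a resolution, and let $Y^\circ\subseteq Y$ be a dense open set over which it is an isomorphism.
In characteristic zero, quotients by reductive groups commute with arbitrary base change \cite[Theorem 1.1]{MFK}.
Therefore $\Gamma\times_YY_1\to Y_1$ is a good quotient, and it sends closed $G$-stable subsets to closed subsets.
Let $\Gamma_1$ be the closure of the preimage of $Y^\circ$ in $\Gamma\times_YY_1$.
It is $G$-stable and birational to $\Gamma$.
Its image in $Y_1$ is closed and dense, so $\Gamma_1\to Y_1$ is surjective.

Choose a resolution $W_1\to\Spec C$ that is an isomorphism over $T^*Z$.
By hypothesis $\omega_Z$ is regular on $W_1$.
Since $\Gamma$ meets $T^*Z$, we have a rational map $\Gamma_1\dashrightarrow W_1$.
The closure of its graph is proper over $\Gamma_1$, and we let $\Gamma_2$ be a resolution of this closure.
We obtain morphisms
\[
g\colon\Gamma_2\to Y_1,\qquad h\colon\Gamma_2\to W_1,
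\]
with $g$ surjective.
The rational map $P\dashrightarrow\Gamma_2$ is dominant, so \eqref{eq:forms} gives $g^*\omega_U=h^*\omega_Z$.
The right-hand side is regular.
By Lemma~\ref{Lem:descent}, the form $\omega_U$ is regular on $Y_1$.

\emph{Step 3: conclusion.}
The top exterior power $\Omega$ of $\omega_U$ vanishes nowhere on $T^*U$, and it is $A$-regular by Step 2.
Theorem~\ref{Thm:Criterion} shows that $B$ is finitely generated.
As $A\subseteq B$, the form $\omega_U$ is also $B$-regular.
\end{proof}

\subsection{Reductive groups and maximal unipotent subgroups}

We check the hypothesis on derivations in the two cases that we need.

\begin{prop}\label{Prop:reductive}
Let a reductive group $G$ act on a smooth affine variety $Z$.
Then the smooth locus of $X=\Spec\cO(Z)^G$ has a symplectic closure.
\end{prop}

\begin{proof}
By Luna's slice theorem \cite[\S III]{Lun}, the quotient map is an \'etale locally trivial $G$-fibration over a dense open subset of $X$.
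So there is an \'etale map $X'\to X$, with $X'$ affine and nonempty, such that $Z\times_XX'\cong X'\times F$ equivariantly over $X'$, for some affine $G$-scheme $F$.
Every derivation of $\cO(X')$ extends to an invariant derivation of $\cO(X')\otimes\cO(F)$.
The formation of \eqref{eq:der} commutes with \'etale base change, so its cokernel is torsion.
Now apply Theorem~\ref{Thm:Quotient}.
\end{proof}

For unipotent invariants we rely on the case of the basic affine space.
Let $G$ be connected, simply connected and semisimple, with maximal unipotent subgroup $N$.
Then $\cO(T^*(G/N))$ is finitely generated by Ginzburg--Riche \cite{GR}, and its spectrum has symplectic singularities by Gannon \cite{Gan}.
In our terminology, $G/N$ has a symplectic closure.

\begin{prop}\label{Prop:unipotent}
Let a reductive group $G$ act on a smooth quasi-affine variety $Z$ that has a symplectic closure, and let $N\subseteq G$ be a maximal connected unipotent subgroup.
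Then the smooth locus of $\Spec\cO(Z)^N$ has a symplectic closure.
\end{prop}

\begin{proof}
We may replace $G$ by the simply connected cover of the derived group of its identity component.
The variety $\widetilde Z=Z\times G/N$ has a symplectic closure.
Restriction to $Z\times\{N\}$ identifies $\cO(\widetilde Z)^G$ with $R=\cO(Z)^N$.
An $N$-invariant vector field $\delta$ on $Z$ gives a $G$-invariant vector field on $\widetilde Z$, with value $(g_*\delta_{g^{-1}z},0)$ at $(z,gN)$.
The two vector fields induce the same derivation of $R$.
By Theorem~\ref{Thm:Quotient}, it is enough to show that $\Der(\cO(Z))^N\to\Der(R)$ has torsion cokernel.

Apply the local structure theorem \cite{BLV}, \cite[\S2]{Kno} to the affine variety $\overline Z=\Spec\cO(Z)$.
It provides a highest weight vector $f\in R$, a parabolic subgroup $Q=Q_u\rtimes L$ containing $N$, and an $L$-stable closed subvariety $Z'\subseteq\overline Z_f$, such that $[L,L]$ acts trivially on $Z'$ and the action map $Q_u\times Z'\to\overline Z_f$ is an isomorphism.
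The group $N=Q_u\rtimes(N\cap L)$ then acts only on the first factor, and it acts transitively there.
Thus $R_f=\cO(Z')$, and each derivation of $R_f$ extends to an $N$-invariant derivation of $\cO(Z)_f$.
After multiplication by a power of $f$, the extension preserves $\cO(Z)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:B}]
By Propositions~\ref{Prop:reductive} and~\ref{Prop:unipotent}, the smooth locus $U$ of $\Spec R$ has a symplectic closure.
So $S(R)$ is finitely generated, normal and Gorenstein, and its spectrum has symplectic singularities.
Lemma~\ref{Lem:big} and Nagata's Theorem give $\Cl(S(R))\cong\Cl(T^*U)$.
Since $T^*U\to U$ is a vector bundle, $\Cl(T^*U)\cong\Cl(U)\cong\Cl(R)$.
\end{proof}

\section{Lifting symbols}\label{sec:lifting}

In this section $U$ is any smooth quasi-affine variety that has a symplectic closure.
We put $B=\cO(T^*U)$ and $W=\Spec B$, and we prove that symbols lift for every $\cD(L,c)$.
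The obstructions lie in cohomology groups of $T^*U$ that are usually nonzero.
We therefore first enlarge $T^*U$.

\subsection{A model without low cohomology}

\begin{prop}\label{Prop:model}
The variety $T^*U$ is an open subset of a smooth variety $M$ such that
\begin{enumerate}
\item the action of $\Gm$ extends to $M$, and $\omega_U$ extends to a symplectic form on $M$;
\item $\cO(M)=B$ and $H^1(M,\cO_M)=H^2(M,\cO_M)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Take a projective $\Gm$-equivariant resolution of $W$ that is an isomorphism over the smooth locus.
Run the minimal model program of Theorem~\ref{Thm:BCHM}(2) over $W$, and call the result $\widetilde W$.
A connected group fixes the numerical classes of curves, so each contraction and each flip is equivariant.
Only curves in fibers over $W$ are contracted, so $\widetilde W\to W$ is an isomorphism over $T^*U$.
Let $M$ be the smooth locus of $\widetilde W$.
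Then $T^*U\subseteq M$, and $\cO(M)=B$.

The form $\omega_U$ is $B$-regular, so it is regular on $M$ and on every resolution of $\widetilde W$.
The divisor of its top power is a canonical divisor of $\widetilde W$.
This divisor is effective and nef over $W$, and it is exceptional by Lemma~\ref{Lem:big}.
By the negativity lemma \cite[Lemma 3.39]{KM} it is zero.
Thus $\omega_U$ is symplectic on $M$, and $\widetilde W$ has symplectic singularities.

The singular locus of the terminal variety $\widetilde W$ has codimension at least $3$ \cite[Corollary 5.18]{KM}.
It is a finite union of strata of even dimension \cite[Theorem 2.3]{Kal}, so its codimension is at least $4$.
As $\widetilde W$ is Cohen--Macaulay, local cohomology gives $H^i(M,\cO_M)=H^i(\widetilde W,\cO_{\widetilde W})$ for $i\le2$.
Both $\widetilde W$ and the affine variety $W$ have rational singularities, so the latter groups vanish for $i>0$.
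\end{proof}

\subsection{From quantizations to operators}

Let $\cA$ be a graded quantization of $M$.
For an open set $V\subseteq U$, let $\cT_k(V)$ be the space of sections of $\cA$ of weight $k$ over $T^*V$.
If $V$ is affine, then so is $T^*V$, and there are exact sequences
\[
0\longrightarrow\cT_{k-1}(V)\xrightarrow{\ \hbar\ }\cT_k(V)\longrightarrow H^0(V,S^kT_U)\longrightarrow0.
\]
For $k<0$ the last term is zero, so $\cT_k=0$ by $\hbar$-adic separatedness.
Hence $\cT_0=\cO_U$.
The direct limit $\cT(\cA)=\varinjlim\cT_k$, taken along multiplication by $\hbar$, is a sheaf of filtered algebras on $U$.
Its associated graded is the sheaf of Poisson algebras $\bigoplus_kS^kT_U$.

\begin{lemm}\label{Lem:lift}
Symbols lift for $\cT(\cA)$.
\end{lemm}

\begin{proof}
Since $H^1(M,\cO_M)=0$, the maps $H^0(M,\cA/\hbar^{n+1})\to H^0(M,\cA/\hbar^n)$ are surjective.
They are maps of rational $\Gm$-modules, so they are surjective in each weight.
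Thus an element of $\cO(M)=B$ of degree $k$ lifts to a global section of $\cA$ of weight $k$.
Its restriction to $T^*U$ is the required section of $\cT_k$.
\end{proof}

\begin{lemm}\label{Lem:even}
If $\cA$ is even, then $\cT(\cA)\cong\cD(\cO_U,\frac12)$, compatibly with symbols.
\end{lemm}

\begin{proof}
The maps $(-1)^k\sigma$ on $\cT_k$ commute with multiplication by $\hbar$.
They define an anti-automorphism $\tau$ of $\cT(\cA)$ that fixes functions and acts by $-1$ on $\cT_1/\cT_0=T_U$.
For $P\in\cT_1$ the element $P+\tau(P)$ is a function, and so $\tau^2(P)=P$.
Hence each vector field $\xi$ has a unique lift $\hat\xi\in\cT_1$ with $\tau(\hat\xi)=-\hat\xi$.
Uniqueness gives
\[
[\hat\xi,\hat\zeta]=\widehat{[\xi,\zeta]},\qquad
\widehat{f\xi}=\tfrac12(f\hat\xi+\hat\xi f)=f\hat\xi+\tfrac12\xi(f).
\]

Let $\dv_a\xi$ be the divergence of $\xi$ with respect to the volume form $\nu_a$ of Subsection~\ref{ssec:diff}.
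By these two identities, the map $\xi\mapsto\hat\xi-\frac12\dv_a\xi$ is $\cO_{V_a}$-linear and preserves brackets.
Moreover $[\hat\xi,f]=\xi(f)$.
So this map extends to a homomorphism $\cD_{V_a}\to\cT(\cA)|_{V_a}$, which is an isomorphism because it is one on associated graded sheaves.
It sends $\xi+\frac12\dv_a\xi$ to $\hat\xi$.
Finally, $\dv_b\xi=\dv_a\xi+\xi(\kappa_{ab})/\kappa_{ab}$ yields
\[
\kappa_{ab}^{1/2}\big(\xi+\tfrac12\dv_b\xi\big)\kappa_{ab}^{-1/2}=\xi+\tfrac12\dv_a\xi .
\]
Thus the local isomorphisms respect the gluing that defines $\cD(\cO_U,\frac12)$.
\end{proof}

\subsection{Moving through the class group}

Line bundles deform along a quantization when $H^2(M,\cO_M)=0$; compare \cite{BPW}.
We need the following version, which keeps track of the restriction to $T^*U$.

\begin{prop}\label{Prop:twist}
For every line bundle $L$ on $U$, symbols lift for $\cD(L,\frac12)$.
\end{prop}

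\begin{proof}
By Theorem~\ref{Thm:BKL} and Proposition~\ref{Prop:model}, there is an even graded quantization $\cA$ of $M$.
Write $L=\cO_U(E)$ for a divisor $E$.
Following Nagata's Theorem, pull $E$ back to $T^*U$ and extend it by closure to a divisor $\overline E$ on $M$.
This divisor is $\Gm$-stable, and it is Cartier because $M$ is smooth.

By Sumihiro's theorem \cite{Sum}, the variety $M$ is covered by stable affine open sets.
On each of them, the fractional ideal of $\overline E$ is generated by homogeneous elements.
We can therefore choose a finite cover by stable affine open sets $M_i$, on which $\overline E$ has homogeneous local equations $\varphi_i$.
We include the sets $T^*V_a$ in this cover, with the local equations of weight $0$ that correspond to the generators $e_a$.
The functions $g_{ij}=\varphi_i/\varphi_j$ form a cocycle of homogeneous units, which extends the cocycle $(g_{ab})$.

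We lift it to a cocycle of homogeneous units $\hat g_{ij}\in\cA(M_i\cap M_j)$.
Start with arbitrary lifts of the same weights; these are units by completeness.
Suppose that the cocycle condition holds modulo $\hbar^n$, with $n\ge1$, and write
\[
\hat g_{ij}\hat g_{jk}\equiv(1+\hbar^nc_{ijk})\,\hat g_{ik}\pmod{\hbar^{n+1}}.
\]
By associativity, $(c_{ijk})$ is a \v{C}ech $2$-cocycle with values in $\cO_M$, and it has weight $-n$.
As $H^2(M,\cO_M)=0$, it is the coboundary of a cochain $(u_{ij})$ of weight $-n$.
Replace $\hat g_{ij}$ by $(1-\hbar^n\hat u_{ij})\hat g_{ij}$, where $\hat u_{ij}$ is a homogeneous lift of $u_{ij}$.
The cocycle condition now holds modulo $\hbar^{n+1}$, and the process converges.

Gluing the sheaves $\cA|_{M_i}$ by conjugation with the $\hat g_{ij}$ produces a graded quantization $\cA'$ of $M$.
On $T^*V_a\cap T^*V_b$ the element $\hat g_{ab}$ has weight $0$.
Since $\cT_0=\cO_U$, it equals $g_{ab}$.
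Hence $\cT(\cA')$ is obtained by regluing $\cT(\cA)$ with conjugation by the $g_{ab}$.
Lemma~\ref{Lem:even} gives $\cT(\cA')\cong\cD(L,\frac12)$, and we conclude by Lemma~\ref{Lem:lift}.
\end{proof}

The canonical class need not be divisible by $2$ in the class group, so Proposition~\ref{Prop:twist} does not yet cover untwisted operators.
The next lemma closes this gap.

\begin{lemm}\label{Lem:interpolate}
If symbols lift for $\cD(L,c)$ for infinitely many $c\in\C$, then they lift for all $c\in\C$.
\end{lemm}

\begin{proof}
Call a $\C[s]$-module \emph{thin} if it is torsion-free and no nonzero element of it is divisible by $s-c$ for infinitely many $c$.
Free modules are thin, and so are submodules of thin modules.
Extensions of thin modules are thin too.
Indeed, an element of the extension that is divisible by infinitely many $s-c$ lies in the submodule.
It is divisible by the same elements there, because the quotient is torsion-free.

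Let $\cF_k\subseteq\cD(L,s)$ be the part of order at most $k$.
It is flat over $\C[s]$, and $\cF_k/\cF_{k-1}=S^kT_U\otimes\C[s]$.
Consider the connecting maps
\[
\partial_k\colon H^0(U,S^kT_U)\otimes\C[s]\longrightarrow H^1(U,\cF_{k-1}).
\]
We show by induction on $k$ that $\partial_k=0$ and that $H^1(U,\cF_k)$ is thin, starting from $\cF_{-1}=0$.

Let $b\in H^0(U,S^kT_U)$.
If symbols lift for $\cD(L,c)$, then $\partial_k(b)$ maps to zero in $H^1(U,\cF_{k-1}/(s-c))$.
By the long exact sequence for multiplication by $s-c$, the element $\partial_k(b)$ is divisible by $s-c$.
This happens for infinitely many $c$, and $H^1(U,\cF_{k-1})$ is thin, so $\partial_k(b)=0$.
By linearity $\partial_k=0$.
The sequence
\[
0\longrightarrow H^1(U,\cF_{k-1})\longrightarrow H^1(U,\cF_k)\longrightarrow H^1(U,S^kT_U)\otimes\C[s]
\]
is therefore exact, and $H^1(U,\cF_k)$ is thin.

We have shown that every symbol lifts to a global section of $\cD(L,s)$.
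Specializing $s$ finishes the proof.
\end{proof}

\begin{theo}\label{Thm:Lifting}
Let $U$ be a smooth quasi-affine variety that has a symplectic closure.
For every line bundle $L$ on $U$ and every $c\in\C$, we have $\gr H^0(U,\cD(L,c))=\cO(T^*U)$.
\end{theo}

\begin{proof}
Apply Proposition~\ref{Prop:twist} to the line bundles $L\otimes K_U^n$ with $n\in\Z$.
By \eqref{eq:shift}, symbols lift for $\cD(L,c)$ whenever $c\in\frac12+\Z$.
Now use Lemma~\ref{Lem:interpolate}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:A}]
The smooth locus $U$ of $\Spec R$ has a symplectic closure, by Propositions~\ref{Prop:reductive} and~\ref{Prop:unipotent}.
Theorem~\ref{Thm:Lifting} with $c=0$, together with \eqref{eq:global}, gives $\gr D(I)=S(R)$.
This is a finitely generated commutative domain.
Finite generation, the noetherian property on both sides, and the absence of zero-divisors all pass from $\gr D(I)$ to $D(I)$; see \cite[\S1.6]{MR}.
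\end{proof}

\begin{coro}
In the setting of Theorem~\ref{Thm:A}, each $D(I)$ is a maximal order and an Auslander--Gorenstein ring.
If $Z$ is a representation, and $H$ is connected and has no nontrivial characters, then $\gr D(R)$ is factorial.
\end{coro}

\begin{proof}
By Theorems~\ref{Thm:A} and~\ref{Thm:B}, the algebra $\gr D(I)$ is a normal Gorenstein affine domain.
The first two properties then follow from \cite[\S5.1]{MR} and \cite{Bjo}.
Under the last hypothesis $R$ is factorial, so $\Cl(S(R))\cong\Cl(R)=0$.
\end{proof}

\section{Examples}\label{sec:examples}

The first two examples are classical.
They show why the main steps of the proof are needed.

\begin{exam}\label{Ex:line}
Let $G=\{\pm1\}$ act on the line with coordinate $x$, so that $R=\C[u]$ with $u=x^2$.
Let $\xi$ and $\eta$ be the cotangent coordinates dual to $x$ and $u$.
The map $j$ in the proof of Theorem~\ref{Thm:Quotient} is given by $\xi=2x\eta$, and
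\[
A=\C[u,u\eta,u\eta^2]\subsetneq B=\C[u,\eta].
\]
Thus $B$ is not finite over $A$.
We may take $f=u$.
The only height-$1$ prime of $B$ over $f$ is $uB$, and it contracts to the vertex of the quadric cone $\Spec A$.
On the blow-up $Y_1$ of the vertex, the locus $\{f=0\}$ has two components.
The exceptional curve $E_1$ corresponds to $uB$.
The other component $D_1$ is the strict transform of a line, and $B=\cO(Y_1\setminus D_1)$.
\end{exam}

\begin{exam}
Let $\Gm$ act on $\C^2\oplus\C^3$ with weights $1$ and $-1$.
Then $\Spec R$ is the variety of $2\times3$ matrices of rank at most $1$.
Its class group is $\Z$, and the canonical class is a generator.
There is no line bundle $L$ with $L^2\cong K_U^{-1}$.
So $D(R)$ is reached through Lemma~\ref{Lem:interpolate}, and not by Proposition~\ref{Prop:twist} alone.
\end{exam}

\begin{exam}
Theorem~\ref{Thm:A} applies to the rings of invariants and of semi-invariants of every quiver, for every dimension vector.
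It also applies to the algebra of covariants $\cO(V)^N$ of every representation $V$.

Proposition~\ref{Prop:unipotent} gives further cases, with $Z$ not affine.
Let $G$ be connected, simply connected and semisimple, and take $Z=(G/N)^{n-1}$.
Then $\cO(Z)^N$ is the algebra of tensor invariants
\[
R=\bigoplus_{\lambda_1,\dots,\lambda_n}\big(V_{\lambda_1}\otimes\dots\otimes V_{\lambda_n}\big)^G,
\]
where the sum runs over all $n$-tuples of dominant weights.
By Theorem~\ref{Thm:Lifting} and \eqref{eq:global}, the algebra $\gr D(R)$ is finitely generated in this case as well.
\end{exam}

\section{Further directions}\label{sec:further}

Our arguments leave the following questions unanswered.

\begin{itemize}
\item The ring $D(\cO(Z)^G)$ is also conjectured to be simple; see \cite{LS1,VdB}.
We do not prove this.
Theorems~\ref{Thm:A} and~\ref{Thm:B} place the question within the theory of quantizations of symplectic singularities.

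\item Theorem~\ref{Thm:Criterion} is not effective.
Can the orders of a set of generators of $D(\cO(V)^G)$ be bounded in terms of the weights of the representation $V$?

\item Step 2 in the proof of Theorem~\ref{Thm:Quotient} uses the group in order to lift divisors from $Y_1$.
Does the smooth locus of $\Spec R$ have a symplectic closure whenever $R$ is a finitely generated direct summand of a regular affine domain?
By Theorem~\ref{Thm:Lifting}, this would imply that $D(R)$ is noetherian.

\item Which locally acyclic cluster algebras have a smooth locus with a symplectic closure?
In the acyclic case, the description of the height-$1$ primes over a cluster in \cite{GELS} may be a useful starting point.
\end{itemize}

\end{document}
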